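# The exact cost of a diffusion approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a bounded error, the least time-averaged mean-square distance at which a random walk can be coupled with Brownian motion over $n$ steps. For real steps $\xi$ of variance one it is

$$\frac{(E\xi^3)^2}{12\sqrt3\,\pi}\log n+O(1).$$

The theorem holds in every dimension, allows lattice steps, and describes all nearly optimal couplings. We deduce sharp asymptotics for the Γ-divergence of Dupuis and Mao on path space, and for the distance between a reaction network and its diffusion approximation.

## 1. The question and the results

For Γ the class of bounded $b$-Lipschitz functions, Dupuis and Mao [DM] study

$$G_b(\mu\|\nu)=\sup_{g\in\Gamma}\Big\{\int g\,d\mu-\log\int e^g d\nu\Big\}=\inf_{\mu'}\{bW_1(\mu,\mu')+R(\mu'\|\nu)\}.\tag{1}$$

Here $R$ is relative entropy and $W_p$ is Wasserstein distance. They want a divergence that compares a lattice process, such as a reaction network, with its diffusion approximation, and that scales well with system size and time. They leave that comparison open. We solve it by first finding the sharp mean-square form of the Komlós–Major–Tusnády (KMT) theorem.

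Paths are compared in root-mean-square distance over the time horizon. Thus $b\sum_{k=1}^nf_k(x_k)$ is $nb$-Lipschitz when each $f_k$ is 1-Lipschitz. We often write random variables for their laws.

Let $\Sigma$ be positive definite with eigenvalues $\sigma_a^2$. For a symmetric 3-tensor $M$, written in an orthonormal eigenbasis, put

$$\mathfrak c(\Sigma,M)=\frac1{12\pi}\sum_{a,b,c}\frac{M_{abc}^2}{\sigma_a\sigma_b\sigma_c\sqrt{\sigma_a^2+\sigma_b^2+\sigma_c^2}}.$$

This function is continuous and invariant under $(\Sigma,M)\mapsto(s\Sigma,sM)$ for $s>0$.

**Theorem 1.** Let $S,S'$ be random walks in $\mathbb R^d$ started at $0$. Suppose their steps are centered, have the same covariance $\Sigma>0$, and have finite eighth moments. Put $M=ES_1^{\otimes3}-E(S_1')^{\otimes3}$ and $\mathfrak c=\mathfrak c(\Sigma,M)$. Then

$$\inf_{\text{couplings}}\ \frac1n\sum_{k=1}^nE|S_k-S'_k|^2=\mathfrak c\log n+O(1).$$

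More precisely, there are explicit quadratic polynomials $Q_k$ in the steps of $S$ such that, uniformly over all couplings,

$$\frac1n\sum_{k=1}^nE|S_k-S_k'|^2=\mathfrak c\log n+r^2+O(1+r),\qquad r^2=\frac1n\sum_{k=0}^nE|S_k-S_k'-Q_k|^2,\tag{2}$$

and some coupling has $r=O(1)$.

**Corollary 2.** The two step sequences have a stationary coupling in which their difference is $\Delta_k-\Delta_{k-1}$, with $\Delta$ jointly stationary and square integrable, if and only if their third moments agree.

**Theorem 3.** Suppose also that $S'$ is Gaussian and $S_1$ has all moments. For each $\epsilon\in(0,1)$ there is $C$ such that, for all $n\ge1$ and $0<b\le1$,

$$\sqrt{\mathfrak c\log(b^{-1/2}\wedge n^{1-\epsilon})}-C\ \le\ \frac{G_{nb}(S\|S')}{nb}\ \le\ \sqrt{\mathfrak c\log(b^{-1/2}\wedge n)}+C.$$

For a skewed lattice walk, relative entropy is infinite and the transport cost $nbW_1$ grows like $n\sqrt{\log n}$. Their inf-convolution is nevertheless $O(n)$, which is the scaling sought in [DM].

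Now let $\ell_1,\dots,\ell_m$ span $\mathbb R^d$. Let $\lambda_r\in C_b^2(\mathbb R^d)$ satisfy $\lambda_r\ge\lambda_*>0$. The reaction network $X^N$ starts at $x_0$ and jumps by $\ell_r/N$ at rate $N\lambda_r(X^N)$. Put

$$F=\sum_r\lambda_r\ell_r,\qquad \Sigma=\sum_r\lambda_r\ell_r^{\otimes2},\qquad M=\sum_r\lambda_r\ell_r^{\otimes3},\qquad \dot x_t=F(x_t).$$

The Langevin approximation solves

$$dY^N=F(Y^N)\,dt+N^{-1/2}\sum_r\ell_r\sqrt{\lambda_r(Y^N)}\,dB_r,\qquad Y_0^N=x_0.$$

The linear noise approximation $\widehat Y^N$ is obtained by linearizing the drift and freezing the noise coefficient at $x_t$.

**Theorem 4.** Let $\mathcal C=\int_0^1\mathfrak c(\Sigma(x_t),M(x_t))\,dt$.

(a) On $[0,1]$, for $p=1,2$,

$$W_p(X^N,Y^N)=\big(\sqrt{\mathcal C}+o(1)\big)\frac{\sqrt{\log N}}N.$$

The same holds with $\widehat Y^N$.

(b) On $[0,1]$, for $0\le\beta<2$,

$$G_{N^\beta}(X^N\|\widehat Y^N)=\Big(\sqrt{(1-\beta/2)\,\mathcal C}+o(1)\Big)N^{\beta-1}\sqrt{\log N}.$$

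(c) On $[0,T]$, uniformly in $T\ge1$, $N\ge2$ and $b>0$,

$$G_{Tb}(X^N\|Y^N)\le CT\,\frac{b\sqrt{\log N}+\log N}{N}.$$

Part (c) assumes neither stability nor ergodicity. Mass-action rates satisfy the hypotheses after a cutoff outside a compact subset of the open orthant.

### Previous results and credit

- KMT [KMT] give $\max_{k\le n}|S_k-B_k|=O(\log n)$ under an exponential moment assumption. This order is optimal for the maximum (Bártfai). Einmahl and Zaitsev [Z] treated $\mathbb R^d$. These results bound the quantity in Theorem 1 by $O(\log^2n)$.
- For the single marginal $S_n$, optimal Wasserstein rates are due to Rio [R] and Bonis [B].
- Kurtz [K] couples $X^N$ and $Y^N$ within $O(\log N/N)$ in supremum norm on bounded intervals. Prodhomme [P] treats long times near a stable equilibrium.
- Birrell et al. [BDKPR] extend (1) to general $f$-divergences.

In classical examples the errors of the dyadic KMT construction can be summed in quadrature, so I do not claim the upper order $\log n$ as new there. To my knowledge, the sharp constant, the bounded remainder, the description (2), Corollary 2, and Theorems 3 and 4 are new. The literature is cited from memory. The sharp constant for the supremum norm is not determined here.

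Linearizing a transport problem after heat smoothing follows Caracciolo–Lucibello–Parisi–Sicuro and Ambrosio–Stra–Trevisan [AST]. Transport along an Ornstein–Uhlenbeck flow comes from Otto–Villani and Kim–Milman. Bonis estimated its velocity using exchangeable pairs, and Chatterjee applied Stein's method to KMT. Step 2 in Section 4 is a form of the Boltzmann–Gibbs principle for particle systems. The feedback in Theorem 4(c) follows the generalized couplings of Hairer–Mattingly–Scheutzow.

Besides standard martingale and Gaussian inequalities, we use these results.

- **Talagrand's inequality.** For a standard Gaussian $\gamma$ and Euclidean distance, $W_2^2(\mu,\gamma)\le2R(\mu\|\gamma)$.
- **Bonis [B].** For centered i.i.d. steps with covariance $I$ and finite fourth moment, $W_2(S_n,N(0,nI))=O(1)$.
- **Superposition [AGS, Theorem 8.2.1].** A weakly continuous solution of a continuity equation with square-integrable velocity is the family of marginals of a random integral curve.

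## 2. Notation and heat kernels

Constants may depend on the step laws, but not on $n,t,\tau,b$ or the coupling. We may assume $n\ge8$. Rotate so that $\Sigma=\sigma^2$ with $\sigma$ diagonal. Write the steps as $\sigma\xi_i$ and $\sigma\xi_i'$.

Let $\mathcal U=(\mathbb R^d)^{\{1,\dots,n\}}$ and $\mathcal X=(\mathbb R^d)^{\{0,\dots,n\}}$. On either space, $u\cdot v$ and $|u|$ are Euclidean, and

$$\langle u,v\rangle=\frac{u\cdot v}n,\qquad |u|_p^p=\frac1n\sum_{i,a}|u_i^a|^p,\qquad \|u\|_p^p=E|u|_p^p.$$

For a single random variable, $\|\cdot\|_p$ is the usual norm. Call a random field $u$ *regular* if $\|a\cdot u\|_8\le C|a|$ for all deterministic $a$. Both $\xi$ and $\xi'$ are regular. Let $\gamma$ be standard Gaussian measure on $\mathcal U$.

Define

$$(Dx)_i=\sigma^{-1}(x_i-x_{i-1}),\qquad(\mathsf Su)_k=\sigma\sum_{i\le k}u_i.$$

Let $\hat D$ be the restriction of $D$ to $\{x_0=x_n=0\}$. Its range is $\mathcal U_0=\{u:\sum u_i=0\}$. Set

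$$P_t=e^{-tDD^*},\qquad \hat P_t=e^{-t\hat D\hat D^*},\qquad \tilde P_t=e^{-t\hat D^*\hat D}.$$

In coordinate $a$, these describe a walk jumping to each neighbor at rate $\sigma_a^{-2}$. The walk is, respectively, killed at $0,n+1$, reflected in $\{1,\dots,n\}$, or killed at $0,n$. All three semigroups contract every $|\cdot|_p$, and $\hat D^*\hat P_t=\tilde P_t\hat D^*$. We denote their kernels by $p_t,\hat p_t,\tilde p_t$.

For $1\le t\le2n^2$ write $L=\sqrt t$ and $\omega_i=e^{-\min(i,n-i)/L}$. The kernel on $\mathbb Z$ is

$$p_t^{\mathbb Z}(j)=\frac1{2\pi}\int_{-\pi}^{\pi}e^{\mathrm ij\vartheta-2t\sigma_a^{-2}(1-\cos\vartheta)}d\vartheta.$$

Shifting the contour by $\pm\mathrm i/L$ bounds its discrete derivatives:

$$|\nabla^kp_t^{\mathbb Z}(j)|\le CL^{-1-k}e^{-|j|/L},\qquad k=0,1,2.\tag{3}$$

By the method of images, each interval kernel, including its zero values at killing sites, has the form

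$$p_t^{\mathbb Z}(i-j)+h(i,j),\qquad |h(i,j)|+L|h(i+1,j)-h(i,j)|\le CL^{-1}\omega_i\omega_j.\tag{4}$$

We use the following consequences, which also hold with hats.

- $P_t$ has entries $O(L^{-1})$ and rows of Euclidean norm $O(L^{-1/2})$.
- The rows and columns of $D^*P_t$ have absolute sums $O(L^{-1})$ and Euclidean norms $O(L^{-3/2})$. In particular, its operator norm is $O(L^{-1})$.

## 3. A cubic test function and the identity (2)

For a symmetric tensor $\kappa$, write $\kappa[y,z]^a=\sum_{b,c}\kappa_{abc}y^bz^c$, applied site by site to fields. Put $c_t=E\kappa[P_t\xi,P_t\xi]$. This depends only on the covariance of $\xi$. For $1\le t,\tau\le n^2$ define

$$\varphi_t(u)=\Big\langle\tfrac16\kappa[P_tu,P_tu]-\tfrac12c_t,\ P_tu\Big\rangle,\qquad w_t(u)=\tfrac12P_t\big(\kappa[P_tu,P_tu]-c_t\big),$$

$$q_t=D^*w_t,\qquad \Phi_\tau=\int_1^\tau\varphi_t\,dt,\qquad Q_\tau=\int_1^\tau q_t\,dt.$$

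Then $w_t$ is the gradient of $\varphi_t$ for $\langle\cdot,\cdot\rangle$.

**Lemma 5.** Suppose $|P_tu|_6+|P_tu'|_6\le Ct^{-1/4}$. Put $\varepsilon_t=t^{1/4}|P_t(u-u')|_2$. Then $\varepsilon_t\le C$, $|w_t(u)|_2\le Ct^{-1/2}$, $|q_t(u)|_2\le C/t$, and

$$|q_t(u)-q_t(u')|_2\le Ct^{-1}\varepsilon_t^{1/2},\tag{5}$$

$$|\varphi_t(u)-\varphi_t(u')-\langle w_t(u),u-u'\rangle|\le Ct^{-3/4}\varepsilon_t^{3/2}.\tag{6}$$

For arbitrarily coupled regular fields, the same bounds hold with $\|\cdot\|_p$ and with an expectation on the left of (6). For regular $u$,

$$\|P_tDQ_\tau(u)\|_2\le Ct^{-1/2}.\tag{7}$$

*Proof.* At each site let $A=|P_tu|+|P_tu'|$ and $B=|P_t(u-u')|\le A$. Hölder's inequality gives

$$|AB|_2^2\le|A|_6^3|B|_2,\qquad |AB^2|_1\le|A|_6^{3/2}|B|_2^{3/2}.$$

These yield (5) and, by expanding the cubic, (6). Averaging also over the probability space gives the random versions. The preliminary bounds follow directly from the definitions.

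Since $\|DD^*P_{t+s}\|_{\rm op}\le(t+s)^{-1}$, the left side of (7) is at most $C\int_0^\infty(t+s)^{-1}s^{-1/2}ds\le Ct^{-1/2}$. ∎

For the rest of this section take $\kappa=E\xi_1^{\otimes3}-E(\xi_1')^{\otimes3}$. Put $J_\tau=\frac{\mathfrak c}2\log\tau$.

**Lemma 6.** Each of $E\Phi_\tau(\xi)-E\Phi_\tau(\xi')$, $\|Q_\tau(\xi)\|_2^2$ and $\|Q_\tau(\xi')\|_2^2$ equals $J_\tau+O(1)$.

*Proof.* By independence, $E\varphi_t(\xi)-E\varphi_t(\xi')=\rho(t)$, where

$$\rho(t)=\frac1{6n}\sum_{a,b,c}\kappa_{abc}^2\sum_{i,j}p_t^a(i,j)p_t^b(i,j)p_t^c(i,j).$$

By (3) and (4), replacing $n^{-1}\sum_{i,j}$ by the corresponding sum over $j\in\mathbb Z$ costs $O((nL)^{-1})$. Fourier inversion and Laplace's method evaluate that sum, up to $O(t^{-2})$, as

$$\frac1{4\pi^2}\int_{\mathbb R^2}e^{-t(y^2/\sigma_a^2+z^2/\sigma_b^2+(y+z)^2/\sigma_c^2)}dy\,dz=\frac{\sigma_a\sigma_b\sigma_c}{4\pi t\sqrt{\sigma_a^2+\sigma_b^2+\sigma_c^2}}.$$

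Since $M_{abc}=\sigma_a\sigma_b\sigma_c\kappa_{abc}$, we obtain

$$\rho(t)=\frac{\mathfrak c}{2t}+O(t^{-2}+n^{-1}t^{-1/2}),\qquad1\le t\le2n^2.$$

Integration proves the first claim.

For $Z\sim\gamma$, Wick's formula gives

$$E\langle q_s(Z),q_t(Z)\rangle=\frac1{2n}\sum_{a,b,c}\kappa_{abc}^2\sum_{i,j}(-\dot p^a_{s+t}p^b_{s+t}p^c_{s+t})(i,j)=-\rho'(s+t).$$

Therefore

$$\|Q_\tau(Z)\|_2^2=\int_2^{\tau+1}\rho-\int_{\tau+1}^{2\tau}\rho=J_\tau+O(1).$$

For general steps, split each centered quadratic form into terms involving two distinct sites and terms involving one site. These parts are orthogonal. The variance of the first depends only on the covariance of the steps.

The second part of each entry of $q_t$ has $L^2$ norm $O(t^{-5/4})$. Indeed, rows of $D^*P_t$ have norm $O(L^{-3/2})$, and the matrix $(p_t^b(i,j)p_t^c(i,j))_{i,j}$ has operator norm $O(L^{-1})$. This bound is integrable in $t$, so the second part contributes $O(1)$. ∎

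**Proof of (2).** Set $Q=Q_{n^2}(\xi)$ and $\Delta=\mathsf S(\xi-\xi')$, so $r=\|\Delta-Q\|_2$. By (7),

$$t^{1/4}\|P_t(\xi-\xi')\|_2\le C\min\{1,t^{-1/4}(1+r)\}.$$

For $a\ge0$ we have

$$\int_0^\infty t^{-3/4}\min\{1,at^{-1/4}\}^{3/2}dt=12a.\tag{8}$$

Integrating (6) and using Lemma 6 therefore gives

$$E\langle Q,\Delta\rangle=\mathfrak c\log n+O(1+r).$$

Insert this and Lemma 6 into $r^2=\|\Delta\|_2^2-2E\langle Q,\Delta\rangle+\|Q\|_2^2$. ∎

It remains to construct a coupling with bounded $r$.

## 4. The velocity of the stochastic heat flow

In this section $\kappa=E\xi_1^{\otimes3}$. Let $Z$ be an independent standard Gaussian on $\mathcal U_0$, and set

$$X_t=\hat P_t\xi+(1-\hat P_{2t})^{1/2}Z.$$

This field is regular, has covariance $I$, and has the same sum as $\xi$. Let $\mu_t$ be its law. The limit $\mu_\infty$ is the law of $\bar\xi+Z$, where $\bar\xi$ is the constant field equal to the sample mean.

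Conditionally on $\bar\xi$, this is an Ornstein–Uhlenbeck evolution on $\mathcal U_0$. Put

$$f_t=\frac{d\mu_t}{d\mu_\infty},\qquad v_t=\hat D^*\nabla_{\mathcal U_0}\log f_t,$$

and regard $v_t$ as an element of $\mathcal X$ vanishing at both ends. The Fokker–Planck equation and entropy dissipation identity read

$$\partial_t\mu_t=\operatorname{div}(\mu_t\hat Dv_t),\qquad-\frac d{dt}R(\mu_t\|\mu_\infty)=n\|v_t(X_t)\|_2^2.\tag{9}$$

The following estimate is the main step of the paper.

**Proposition 7.** For $1\le t\le n^2$,

$$\|v_t(X_t)-q_t(X_t)\|_2\le Ce_t,\qquad e_t=t^{-13/12}+t^{-3/4}n^{-1/2}.$$

Note that $\int_1^{n^2}e_t\,dt\le C$ and $e_t\le2/t$. In particular, $\|v_t(X_t)\|_2\le C/t$.

*Proof.* Fix $t$ and write $X=X_t$. On $\mathcal U_0$ let $K=\hat P_{2t}(1-\hat P_{2t})^{-1}$. Put

$$\eta=K^{1/2}Z,\qquad U=\xi-\eta,\qquad m=\hat P_tX.$$

Differentiating the Gaussian mixture density gives the first identity below. The other two are algebraic:

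$$v_t(X)=\tilde P_tE[\hat D^*U\mid X],\qquad\xi=m+(1-\hat P_{2t})U,\qquad\eta=m-\hat P_{2t}U.\tag{10}$$

The inequality $x/(e^x-1)\le e^{-x/2}$ gives $\hat D^*K\hat D\le(2t)^{-1}\tilde P_t$ as quadratic forms. Testing against the indicator of an interval yields

$$\|\eta_i-\eta_j\|_2^2\le C\min\{|i-j|L^{-2},\ |i-j|^2L^{-3}\}.\tag{11}$$

Throughout this proof, the notation $A\approx B+O(a)$ means precisely

$$\|E[A-B\mid X]\|_2\le Ca.$$

**Step 1: an exchange identity.** Let $\pi$ be an involution of the sites. Put $u=\xi-\xi\circ\pi\in\mathcal U_0$ and $s^2=u\cdot Ku$. Let $F=F(\xi)$ and $F^\pi=F(\xi\circ\pi)$. For any affine function $G$ of $Z$, we claim

$$FG\approx F^\pi\big\{G-u\cdot(G\eta-E[G\eta])\big\}+O(\|G\|_2\|Fs^2\|_2).\tag{12}$$

Put $h=K^{1/2}u$. Exchangeability followed by a Gaussian translation gives

$$E[FG1_{s\le1}\mid X]=E\big[F^\pi G(Z+h)e^{-h\cdot Z-s^2/2}1_{s\le1}\mid X\big].$$

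Here $h\cdot Z=u\cdot\eta$ and $G(Z+h)=G+u\cdot E[G\eta]$. Conditionally on $\xi$, expansion to first order in $h$ has $L^2$ error at most $C|F^\pi|\|G\|_2s^2$.

On $\{s>1\}$, both expressions in (12) have conditional $L^2$ norm at most $C(|F|+|F^\pi|)\|G\|_2s^2$. Since $\|F^\pi s^2\|_2=\|Fs^2\|_2$, this proves (12).

For $1\le k<n$ define

$$\delta_k=\xi_k-\xi_{k+1},\quad\zeta_k=\eta_k-\eta_{k+1},\quad\theta_k=\tfrac12\delta_k\delta_k^{\mathsf T}-I,\quad V_k=\delta_k-\zeta_k.$$

Thus $V=\sigma\hat D^*U$ and $\|\zeta_k\|_2\le CL^{-3/2}$.

Let $F$ be $1$, or a coordinate of $\xi_j$ with $j\notin\{k,k+1\}$. Apply (12) to $F\delta_k$, with $G=1$ and $\pi=(k\ k+1)$. Since $\delta_k$ changes sign and $u\cdot\eta=\delta_k\cdot\zeta_k$, we get

$$FV_k\approx F\theta_k\zeta_k+O(L^{-3}).\tag{13}$$

**Step 2: removing nonlinear local terms.** Let $F$ be a polynomial with bounded coefficients in $(\xi_i)_{i\in I}$, where $|I|\le4$. Suppose it has degree at most two in each $\xi_i$, and that $EF=0$ and $E[F\xi_i]=0$ for all $i$. We claim that, for every $k$,

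$$F\zeta_k\approx O(e_t).\tag{14}$$

Let $\ell=\lfloor\min(L^{4/3},n/8)\rfloor$. Choose greedily $\ell$ copies $I_1,\dots,I_\ell$ of $I$, disjoint from each other and from $I$, with each site within $8\ell$ of its original. Let $\pi_j$ exchange $I$ with $I_j$.

Apply (12) with $G$ a coordinate of $\zeta_k$. By (11) and the eighth moment assumption, the error is $O(\|G\|_2\ell/L^2)$. With $z=G\eta-E[G\eta]$, the main term is

$$T_j=F(\xi_{I_j})\Big\{G-\sum_{i\in I}(\xi_i-\xi_{\pi_ji})\cdot(z_i-z_{\pi_ji})\Big\}.$$

Given $(Z,\xi_I)$, the $T_j$ are independent and centered. Also $\|T_j\|_2\le C\|G\|_2$. Averaging over $j$ gives

$$\|E[FG\mid X]\|_2\le CL^{-3/2}(\ell^{-1/2}+\ell L^{-2})\le Ce_t.$$

**Step 3: the conditional mean.** We claim

$$\xi_i\approx m_i+O(L^{-1}).\tag{15}$$

By (10), $\xi-m=A\sigma^{-1}V$, where $A=\int_0^{2t}\hat P_s\hat D\,ds$. The rows of $A$ have absolute sums $O(L)$ and Euclidean norms $O(L^{1/2})$.

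By (13), replacing $V_k$ with $\theta_k\zeta_k$ costs $O(L^{-2})$. Given $Z$, the latter variables are centered and 1-dependent. Their weighted sum therefore has $L^2$ norm $O(L^{1/2}L^{-3/2})$. This proves (15).

**Step 4: identifying the velocity.** Let $2\le k\le n-2$ and $y_k=(\xi_k+\xi_{k+1})/2$. Every entry of $\theta_k-\kappa[y_k,\cdot]$ satisfies the hypotheses of Step 2. Using (13), (14) and then (10), we find

$$V_k\approx\kappa[y_k,m_k-m_{k+1}]-\kappa[y_k,(\tilde P_{2t}V)_k]+O(e_t).\tag{16}$$

Interpolating (15) with the $O(1)$ bound in $L^8$ gives

$$\|E[\xi_i\mid X]-m_i\|_{8/3}\le CL^{-2/3}.$$

Since $\|m_k-m_{k+1}\|_8\le CL^{-3/2}$, Hölder's inequality yields

$$\kappa[y_k,m_k-m_{k+1}]\approx\tfrac12\kappa[m_k,m_k]-\tfrac12\kappa[m_{k+1},m_{k+1}]+O(L^{-13/6}).$$

The second term of (16) consists of sums $\sum_j\tilde p^c_{2t}(k,j)y_k^bV_j^c$. If $|j-k|\ge2$, then (13) and (14) give $y_k^bV_j^c\approx O(e_t)$. Here (14) applies because $y_k$ and $\theta_j$ are centered functions of disjoint sets of sites. The weights sum to at most one.

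For the three terms with $|j-k|\le1$, replace $\tilde p_{2t}(k,j)$ by $\tilde p_{2t}(k,k)$. By (3), (4) and the evenness of $p^{\mathbb Z}$, this costs $O(L^{-3}+L^{-2}\omega_k)$. Dropping the $\zeta_j$ costs $O(L^{-5/2})$. What remains is

$$\tilde p^c_{2t}(k,k)\,y_k^b(\xi_{k-1}^c-\xi_{k+2}^c).$$

This changes sign when sites $k-1$ and $k+2$ are exchanged. By (11) and (12), it is $\approx O(L^{-5/2})$.

At $k=1,n-1$, use instead $V_k\approx O(L^{-3/2})$, which follows from (13). The quadratic main term there is $O(L^{-2})$ in $L^2$. Since $|\omega|_2\le C(L/n)^{1/2}$, summing the squared errors and applying (10) gives

$$\big\|v_t(X)-\tfrac12\hat D^*\hat P_t\kappa[m,m]\big\|_2\le Ce_t.$$

Finally, (4) gives $\|(\hat P_tX-P_tX)_i\|_4\le CL^{-1/2}\omega_i$. It also shows that row $k$ of $\hat D^*\hat P_t-D^*P_t$ has absolute sum at most $CL^{-1}\omega_k$. Removing all hats therefore costs $CL^{-2}|\omega|_2\le Ce_t$. Subtracting expectations finishes the proof, because $Ev_t(X)=0$ and $X$ has covariance $I$. ∎

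## 5. Construction of the optimal couplings

**Proposition 8.** Let $\kappa=E\xi_1^{\otimes3}$. For $1\le\tau\le n^2$ there is a field $\xi^\tau$, coupled with $\xi$, such that $\Delta=\mathsf S(\xi-\xi^\tau)$ satisfies

$$\|\Delta-Q_\tau(\xi)\|_2+\|\Delta_n\|_2\le C,\qquad R(\xi^\tau\|\gamma)\le Cn/\tau.$$

For $\tau=n^2$, we may take $\xi^\tau\sim\gamma$.

*Proof.* On $\mathcal U_0$ we have $|\mathsf Su|^2=u\cdot(\hat D\hat D^*)^{-1}u$. The functions $(1-e^{-x})^2/x$ and $(1-e^{-2x})/x$ are bounded, so $\|\mathsf S(\xi-X_1)\|_2\le C$.

By (9), superposition and gluing, there is a process $Y_t\sim\mu_t$ with $Y_1=X_1$ and $\dot Y_t=-\hat Dv_t(Y_t)$. Thus

$$\mathsf S(\xi-Y_\tau)=\mathsf S(\xi-X_1)+\int_1^\tau v_t(Y_t)\,dt.$$

In particular, $\|\mathsf S(\xi-Y_t)\|_2\le C(1+\log t)$. Estimate (5) now gives

$$\|q_t(Y_t)-q_t(\xi)\|_2\le Ct^{-9/8}(1+\log t)^{1/2}.$$

This is integrable. Together with Proposition 7, it proves

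$$\|\mathsf S(\xi-Y_\tau)-Q_\tau(\xi)\|_2\le C.$$

The spectral gap of $\hat D\hat D^*$ on $\mathcal U_0$ is at least $c/n^2$. The Gaussian logarithmic Sobolev inequality, applied conditionally on $\bar\xi$, gives

$$R(\mu_{n^2}\|\mu_\infty)\le Cn^3\|v_{n^2}(X_{n^2})\|_2^2\le C/n.$$

Integrating (9) yields $R(\mu_\tau\|\mu_\infty)\le Cn/\tau$.

The sample mean of $Y_\tau$ is still $\bar\xi$. By Bonis's theorem, a Markov kernel replaces it with an $N(0,I/n)$ vector at $L^2$ distance $C/n$. Apply this kernel, leaving the $\mathcal U_0$ component unchanged, to obtain $\xi^\tau$. Each partial sum changes by $O(1)$ in $L^2$. The kernel maps $\mu_\infty$ to $\gamma$, so data processing gives the entropy bound.

When $\tau=n^2$, Talagrand's inequality moves $\xi^\tau$ to a standard Gaussian at Euclidean $L^2$ distance $Cn^{-1/2}$. Again every partial sum changes by $O(1)$. ∎

**Proof of Theorem 1.** Couple both $\xi$ and $\xi'$ to the same Gaussian using Proposition 8. Let $\kappa_1,\kappa_2$ be their third moment tensors. Then

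$$\big\|\mathsf S(\xi-\xi')-Q^{\kappa_1}_{n^2}(\xi)+Q^{\kappa_2}_{n^2}(\xi')\big\|_2\le C.$$

By (7), $\|P_t(\xi-\xi')\|_2\le Ct^{-1/2}$. Hence (5) allows us to replace $Q^{\kappa_2}_{n^2}(\xi')$ by $Q^{\kappa_2}_{n^2}(\xi)$ at bounded cost. Since $Q$ is linear in $\kappa$, this coupling has $r=O(1)$. Identity (2) now gives both bounds. ∎

**Proof of Corollary 2.** If $M=0$, view these couplings, together with $\Delta=S-S'$, from a uniformly chosen time in $\{1,\dots,n\}$. The second moment bound gives tightness. Every weak limit is a stationary coupling of the required kind.

Conversely, such a coupling has $E|S_k-S_k'|^2\le4E|\Delta_0|^2$. Theorem 1 forces $M=0$. ∎

## 6. The Γ-divergence

For the lower bound we turn $\Phi_\tau$ into a Lipschitz test function.

**Lemma 9.** Suppose both step laws have all moments, and let $1\le\tau\le n^{2-2\epsilon}$. There is a bounded $g:\mathcal U\to\mathbb R$ such that $Eg(\xi)-Eg(\xi')\ge J_\tau-C$ and

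$$|g(u+Dx+y)-g(u)|\le(\sqrt{J_\tau}+C)|x|_2+C\sqrt\tau\,|y|_2\tag{17}$$

for all $u,y\in\mathcal U$ and $x\in\mathcal X$. Here $C\ge1$ may depend on $\epsilon$.

*Proof.* Take $\kappa$ as in Lemma 6. For large $C_0$, let

$$\mathcal G=\big\{u:\ |Q_\tau(u)|_2^2\le J_\tau+C_0,\quad |P_tu|_6\le C_0t^{-1/4}\text{ for }1\le t\le\tau\big\}.$$

We first show that each of $\xi,\xi'$ lies outside $\mathcal G$ with probability $O(1/n)$. If $A^{(i)}$ denotes a function $A$ of the steps after resampling step $i$, Burkholder's inequality gives

$$\|A-EA\|_p\le C_p\sqrt n\max_i\|A-A^{(i)}\|_p.$$

For $A=t^{3/2}|P_t\xi|_6^6$, the kernel bounds give $\|A-A^{(i)}\|_p\le C_pt^{1/4}/n$. They also give

$$\|(Q_\tau)_k\|_p\le C_p\log\tau,\qquad\sum_k\|(Q_\tau-Q_\tau^{(i)})_k\|_p\le C_p\int_1^\tau t^{-3/4}dt\le C_p\tau^{1/4}.$$

Thus both $t^{3/2}|P_t\xi|_6^6$ and $|Q_\tau(\xi)|_2^2$ have $L^p$ fluctuations at most $C_pn^{-\epsilon/2}\log n$. Take $p$ large and use a union bound over dyadic $t$. Contractivity handles the remaining $t$. This proves the probability bound.

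For $u,u'\in\mathcal G$ with $u-u'=Dx+y$, we have

$$\varepsilon_t^{3/2}\le C\min\{1,t^{-1/4}|x|_2\}^{3/2}+Ct^{1/4}|y|_2.$$

By Lemma 5 and (8), $|\Phi_\tau(u)-\Phi_\tau(u')|$ is at most the right side of (17).

Taking the infimum of that right side over decompositions $Dx+y$ defines a norm. Extend $\Phi_\tau|_{\mathcal G}$ as a 1-Lipschitz function for this norm, using McShane's formula. Truncate the extension at $\pm\sup_{\mathcal G}|\Phi_\tau|=O(\tau^{1/4})$, and call the result $g$.

Since $\|\Phi_\tau(\xi)\|_2\le C\tau^{1/4}$, Cauchy–Schwarz gives

$$E|g(\xi)-\Phi_\tau(\xi)|\le C\tau^{1/4}n^{-1/2}\le C.$$

The same holds for $\xi'$. Lemma 6 finishes the proof. ∎

**Proof of Theorem 3.** If $b^{-1}\le n^2$, use $\mathsf S\xi^\tau$ with $\tau=b^{-1}$ as the intermediate law in (1). Proposition 8 and Lemma 6 give

$$G_{nb}(S\|S')\le nb(\sqrt{J_\tau}+C)+Cn/\tau.$$

Otherwise use the Gaussian coupling with $\tau=n^2$, which has no entropy cost. This proves the upper bound.

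For the lower bound put $\tau=b^{-1}\wedge n^{2-2\epsilon}$ and $a=nb/(\sqrt{J_\tau}+C)$. By (17), $x\mapsto ag(Dx)$ is admissible in (1), and $g$ has Euclidean Lipschitz constant $C\sqrt{\tau/n}$. Gaussian concentration gives

$$G_{nb}(S\|S')\ge a(J_\tau-C)-Ca^2\tau/n\ge nb(\sqrt{J_\tau}-C'),$$

because $b\tau\le1$. ∎

## 7. Reaction networks

In this section $|\cdot|_2$ is the norm of $L^2[0,1]$. Two features are not yet covered: the rates depend on the state, and the drift feeds errors back into the path.

### 7.1 Changing the driving noise

Consider equations

$$X_t=x_0+\int_0^tF(X_s)\,ds+\frac1N\sum_j\ell_jZ_j(T_j(t)),\qquad T_j(t)=N\int_0^t\alpha_j(s,X_s)\,ds.\tag{18}$$

The finitely many drivers $Z_j$ are independent. Each is a nonzero linear combination of a Brownian motion and an independent compensated Poisson process. The clock rates $\alpha_j$ are uniformly Lipschitz in space and lie in $[\underline\alpha_j,\overline\alpha_j]\subset(0,\infty)$.

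We use the standard time-change representation [EK, Chapter 6]. If $\mathcal L_j$ generates $\ell_jZ_j/N$, the jump diffusion with generator $F\cdot\nabla+N\sum_j\alpha_j\mathcal L_j$ has a version satisfying (18). By a solution we always mean this version, whose law is determined by the generator. The Burkholder and Gronwall inequalities give

$$\Big\|\sup_{t\le1}|X_t-x_t|\Big\|_p\le C_pN^{-1/2}.\tag{19}$$

The following is a mean-square version of Kurtz's comparison argument.

**Lemma 10.** Let $X'$ solve (18) with drivers $Z_j'$ having the same variances as $Z_j$. Let $\mathfrak c_j$ be the constant of Theorem 1 for the steps $Z_j(1),Z_j'(1)$. Then

$$NW_2(X,X')\le C_F\sum_j|\ell_j|\sqrt{(\overline\alpha_j/\underline\alpha_j)\,\mathfrak c_j\log N}+C.$$

Here $C_F$ depends only on the Lipschitz constant of $F$, and $C$ is independent of $N$ and $x_0$.

*Proof.* Couple each pair of drivers at integer times up to $\lceil N\overline\alpha_j\rceil$ using Theorem 1, independently over $j$. Fill in the paths and attach $X,X'$ using their conditional laws. The comparison below is pathwise, so no joint adaptedness is needed.

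Put $e=N(X-X')$. The clocks satisfy $\sup_t|T_j-T_j'|\le C|e|_2$. Define

$$\Omega_j(s)=\sup_{s'\ge0}\frac{|Z_j'(s')-Z_j'(s)|}{(1+|s'-s|)^{2/3}}.$$

Maximal inequalities on dyadic ranges give $\sup_s\|\Omega_j(s)\|_6<\infty$. Subtracting the equations and applying Gronwall's inequality yields

$$|e|_2\le C_F\sum_j|\ell_j|\,|(Z_j-Z_j')\circ T_j|_2+C(1+|e|_2)^{2/3}\sum_j|\Omega_j\circ T_j|_2.$$

By Young's inequality, the last term is at most

$$\tfrac12(1+|e|_2)+C\Big(\sum_j|\Omega_j\circ T_j|_2\Big)^3.$$

For any $f$, a change of variables gives

$$|f\circ T_j|_2^2\le\frac1{N\underline\alpha_j}\int_0^{N\overline\alpha_j}|f|^2.$$

Absorb $\frac12|e|_2$ and take $L^2$ norms. Fluctuations between integer times contribute only $O(1)$. ∎

### 7.2 Reduction to independent increments

Fix $0<\epsilon<\min(1,\lambda_*/6)$. Constants may now depend on $\epsilon$, except for $C_*$.

Divide $[0,1]$ into sufficiently many equal intervals $I_1,\dots,I_{k_0}$. Choose rates $\lambda_r^0(t)$, constant on each interval, with

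$$2\epsilon\le\lambda_r(x_t)-\lambda_r^0(t)\le3\epsilon.$$

Let $\alpha_r(t,y)$ be the projection of $(\lambda_r(y)-\lambda_r^0(t))/\epsilon$ onto $[1,4]$. Put $\delta=\lambda_*/32$.

Consider four versions of (18). The table lists the pairs (driver, clock rate) used in direction $\ell_r$. Each $\Pi$ is an independent compensated unit Poisson process, and each $B$ is an independent standard Brownian motion.

| Model | Drivers and clock rates |
|---|---|
| 1 | $(\Pi(s),\lambda_r^0)$, $(\Pi(\epsilon s),\alpha_r)$ |
| 2 | $(2\Pi(s/8)+B(s/2),\lambda_r^0)$, $(\Pi(\epsilon s),\alpha_r)$ |
| 3 | $(2\Pi(s/8),\lambda_r^0)$, $(B(s),\lambda_r^0/2-\delta\alpha_r)$, $(\Pi(\epsilon s)+B(\delta s),\alpha_r)$ |
| 4 | $(2\Pi(s/8),\lambda_r^0)$, $(B(s),\lambda_r^0/2-\delta\alpha_r)$, $(B((\epsilon+\delta)s),\alpha_r)$ |

All clock rates are bounded away from zero. We compare successive models in the distance $NW_2$.

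- Model 1 agrees with $X^N$ until it leaves a fixed tube around $x$. By (19), their distance is $O(1)$.
- The changed drivers in Models 1 and 2 have the same first three moments. By Lemma 10, the distance is $O(1)$.
- Models 2 and 3 have the same generator.
- Between Models 3 and 4, each changed driver has $\mathfrak c_j\le\epsilon^2/\delta^2$ and clock ratio at most $4$. The distance is at most $C_*\epsilon\sqrt{\log N}+C$.

In Model 4 the jump rates are deterministic. Write its continuous noise as an Itô integral, freeze the coefficient at $x_t$, and linearize the drift. By (19), Itô's isometry and Gronwall's inequality, this costs $O(1)$ in $NW_2$. The same argument gives

$$W_2(Y^N,\widehat Y^N)=O(1/N).\tag{20}$$

Let $\mathcal Vz$ be the solution $y$ of $y_t=z_t+\int_0^tF'(x_s)y_s\,ds$. We have proved

$$W_2\big(N(X^N-x),\mathcal V(Z+B')\big)\le C_*\epsilon\sqrt{\log N}+C,\qquad N(\widehat Y^N-x)\overset d=\mathcal V(B^0+B').\tag{21}$$

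Here $Z$ is centered, has independent increments, and is Lévy on each $I_k$. Its covariance and third cumulant rates are $N\sum_r\lambda_r^0\ell_r^{\otimes2}$ and $N\sum_r\lambda_r^0\ell_r^{\otimes3}$. The process $B^0$ is Gaussian with the same covariance. The independent Gaussian martingale $B'$ has covariance rate $N\sum_r(\lambda_r(x_t)-\lambda_r^0)\ell_r^{\otimes2}$.

After this rescaling, the Lipschitz constant in part (b) is $a=N^{\beta-1}$. The map $G_a(\cdot\|\nu)$ is $a$-Lipschitz for $W_1$. It therefore suffices to study the two linear models in (21).

### 7.3 Upper bounds in (a) and (b)

Divide each $I_k$ into $N$ cells. The increments of $Z$ over these cells are i.i.d., with a law independent of $N$. Apply Proposition 8 independently on the intervals, and interpolate the new increments by Brownian bridges with the covariance of $B^0$.

The resulting process $Z^\tau$ satisfies $R(Z^\tau\|B^0)\le CN/\tau$. Because the endpoint errors in Proposition 8 are bounded,

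$$\|Z-Z^\tau-\overline Q\|_2\le C,\qquad\|\overline Q\|_2^2\le\tfrac12\mathcal C_\epsilon\log\tau+C.$$

Here $\overline Q$ linearly interpolates the field $Q_\tau$ on each $I_k$. The number $\mathcal C_\epsilon$ is the average of the corresponding constants $\mathfrak c$, so $\mathcal C_\epsilon\to\mathcal C$ as $\epsilon\to0$.

Partial sums of $Q_\tau=D^*\int_1^\tau w_t\,dt$ telescope, and have $L^2$ norm $O(\sqrt\tau)=O(N)$. Consequently,

$$\sup_t\Big\|\int_0^t\overline Q_s\,ds\Big\|_2\le C.$$

The operator $\mathcal V-I$ is a Volterra integral operator with a $C^1$ kernel. Integration by parts gives $\|(\mathcal V-I)\overline Q\|_2\le C$. Hence

$$\|\mathcal V(Z-Z^\tau)\|_2\le\sqrt{\tfrac12\mathcal C_\epsilon\log\tau}+C.$$

For (a), take the Gaussian version with $\tau=N^2$. For (b), take $\tau=N^{2-\beta}$ and use $\mathcal V(Z^\tau+B')$ as the intermediate law in (1). Its entropy cost is at most $CN/\tau=Ca$. Let $N\to\infty$ and then $\epsilon\to0$.

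### 7.4 Lower bounds in (a) and (b)

Choose an independent Gaussian martingale $B''$ so that $B'+B''$ has covariance rate $3\epsilon N\sum_r\ell_r^{\otimes2}$. Both $Z+B'+B''$ and $B^0+B'+B''$ are then Lévy on each $I_k$.

Put $n=N-1$ and $\tau=N^{2-\beta}\wedge n^{2-2\epsilon}$. Let $g_k$ be the function from Lemma 9 for their cell increments on $I_k$, and let $D_k$ be the corresponding normalized difference operator. Let $A_kz$ be the vector of the $N$ cell averages of $z$. Define

$$g(z)=\frac1{k_0}\sum_kE\,g_k\big(D_kA_k(z+B'')\big).$$

Let $J$ be the average of the constants $J_\tau$ over the intervals. Then $J=\frac12\mathcal C_\epsilon'\log\tau$, where $\mathcal C_\epsilon'\to\mathcal C$.

By (17) and Cauchy–Schwarz, for absolutely continuous $h$,

$$|g(z+y+h)-g(z)|\le(\sqrt J+C)|y|_2+C\frac{\sqrt\tau}N|\dot h|_2.\tag{22}$$

For both processes, cell averages differ from left endpoint values by $O(1)$ in $L^2$. Therefore

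$$Eg(Z+B')-Eg(B^0+B')\ge J-C(1+\sqrt J).$$

Since $\mathcal V^{-1}y=y-\int_0^\cdot F'(x_s)y_s\,ds$, estimate (22) shows that $g\circ\mathcal V^{-1}$ is $(\sqrt J+C)$-Lipschitz. It also shows that $g$ has Lipschitz constant $C\sqrt{\tau/N}$ in the Cameron–Martin norm of $B^0+B'$.

Use $a(\sqrt J+C)^{-1}g\circ\mathcal V^{-1}$ in (1). Gaussian concentration gives

$$G_a\big(\mathcal V(Z+B')\,\|\,\mathcal V(B^0+B')\big)\ge a(\sqrt J-C)-Ca^2\tau/N\ge a(\sqrt J-C').$$

Let $N\to\infty$ and then $\epsilon\to0$. This proves (b). Taking $\beta=0$ and using $G_1\le W_1\le W_2$ and (20) proves (a).

### 7.5 Proof of (c)

Apply Lemma 10 directly, with compensated Poisson and Brownian drivers and clock rates $\lambda_r$. From each initial state $y$, it gives a coupling on $[0,1]$ with

$$\|X^N-Y^N\|_2\le h:=C\sqrt{\log N}/N.$$

Choose a deterministic $s(y)\in[1/2,1]$ at which the mean-square discrepancy is at most $2h^2$. Run this coupling until $s(y)$, then restart both processes from the current state of $X^N$. Repeat. Only countably many states occur, so the choices are measurable.

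This constructs $X^N$ and a process $\widetilde Y$ that follows the Langevin equation between restarts. Each restart changes $\widetilde Y$ by at most $2h$ in $L^2$. Attach the driving Brownian motion in each block. Their concatenation $B$ is Brownian for the filtration generated by its past and all completed blocks.

For a large constant $A$, solve

$$d\check Y=\big[F(\check Y)+A(\widetilde Y-\check Y)\big]dt+N^{-1/2}\sum_r\ell_r\sqrt{\lambda_r(\check Y)}\,dB_r,\qquad\check Y_0=x_0.$$

By Itô's formula, $A$ can be chosen so that the conditional mean square of $\widetilde Y-\check Y$ decays at rate at least $2$ within each block. Its $L^2$ norms $a_k$ at successive restarts satisfy $a_{k+1}\le e^{-1/2}a_k+2h$. At most $2T+1$ blocks meet $[0,T]$, so

$$E\int_0^T\big(|\widetilde Y-\check Y|^2+|X^N-\check Y|^2\big)dt\le CTh^2.$$

Uniform ellipticity and the Girsanov entropy bound give $R(\check Y\|Y^N)\le CNTh^2$. Using $\check Y$ in (1), we conclude that

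$$G_{Tb}(X^N\|Y^N)\le CT(bh+Nh^2),$$

which is (c). ∎
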